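\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
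\newcommand{\cY}{\mathcal Y}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\Kn}{K_{\mathrm{num}}}
\newcommand{\tH}{\widetilde H}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RcHom}{\mathrm R\mathcal Hom}
\newcommand{\cEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Der}{Der}

\begin{document}
\title[O'Grady 10 and noncommutative K3 surfaces]{O'Grady 10 and moduli spaces on arbitrary noncommutative K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cD$ be a noncommutative K3 surface with a stability condition admitting moduli spaces. We show that every non-zero integral Hodge class of square at least $-2$ is the class of a semistable object. For every class of positive square, primitive or not, and every generic stability condition, we determine the deformation type of the moduli space. In particular, if $v_0^2=2$, the moduli space of class $2v_0$ is non-empty and has a symplectic resolution of OG10 type. This extends a theorem of Li, Pertusi and Zhao from cubic fourfolds to all noncommutative K3 surfaces. We do not assume that $\cD$ deforms to a twisted K3 surface. We construct such a deformation, using the hyperk\"ahler SYZ theorem.
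\end{abstract}

\maketitle

\section{Introduction}

The moduli space of sheaves on a K3 surface, for a generic polarization and a Mukai vector $mv_0$ with $v_0$ primitive, is governed by the two integers $m$ and $v_0^2$. By work of Mukai, O'Grady, Huybrechts and Yoshioka, it is non-empty exactly when $v_0^2\geq-2$, and it is a deformation of a Hilbert scheme of points when $m=1$. When $m\geq2$ and $v_0^2>0$ it is singular. It then has a symplectic resolution only for $(m,v_0^2)=(2,2)$, and this resolution is O'Grady's ten-dimensional hyperk\"ahler manifold \cite{OG,LS,KLS}.

A \emph{noncommutative K3 surface} is an admissible subcategory of the derived category of a smooth projective variety which has the Serre functor and the Hochschild homology of a K3 surface \cite{MS}. The basic example is the Kuznetsov component $\Ku(Y)$ of a cubic fourfold. For this category, and for stability conditions in the component $\Stab^\dagger(\Ku(Y))$, the picture above is now known to hold. Non-emptiness and the primitive case are due to Bayer, Lahoz, Macr\`i, Nuer, Perry and Stellari \cite{BLM}. The case $(2,2)$ is \cite[Theorem 1.1]{LPZ}, by Li, Pertusi and Zhao, and the remaining cases are due to Sacc\`a \cite{Sac}. There are parallel results for Gushel--Mukai varieties \cite{PPZ,Sac}. Projectivity has recently been proved for many more stability conditions \cite{ALT,NTT}.

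In these works, non-emptiness and the deformation type come from an explicit family of Fano varieties, in which some Kuznetsov component is the derived category of a K3 surface. No such family is available for a general noncommutative K3 surface, and it has been suggested that further examples could lead to new hyperk\"ahler varieties \cite{Kuz}. We show that the theorem of Li, Pertusi and Zhao needs neither the cubic fourfold nor the choice of a component of the stability manifold.

In the following statements, $\cD$ is any noncommutative K3 surface over $\C$, and $\tH(\cD,\Z)$ is its Mukai lattice. We let $\tau$ be any full numerical stability condition on $\cD$ which admits moduli spaces (Definition \ref{def:moduli}).

\begin{thm}[Theorem \ref{thm:type}]\label{thm:A}
Let $v_0\in\tH(\cD,\Z)$ be a Hodge class with $v_0^2=2$, and assume that $\tau$ is generic for $2v_0$. Then $M_\tau(2v_0)$ is a non-empty irreducible projective variety. The blow-up of its reduced singular locus is a symplectic resolution, and is a projective hyperk\"ahler manifold of OG10 type.
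\end{thm}

This is one case of a result for all Mukai vectors.

\begin{thm}[Theorems \ref{thm:nonempty} and \ref{thm:type}]\label{thm:B}
Let $v=mv_0$, where $m\geq1$ and $v_0\in\tH(\cD,\Z)$ is a primitive Hodge class. Assume that $\tau$ is generic for $v$.
\begin{enumerate}
\item The space $M_\tau(v)$ is non-empty if and only if $v_0^2\geq-2$.
\item If $v_0^2>0$, it is a normal irreducible projective symplectic variety of dimension $v^2+2$. It has a symplectic resolution if and only if $m=1$ or $(m,v_0^2)=(2,2)$.
\item If $v_0^2>0$ and $(m,v_0^2)\neq(2,2)$, it is a locally trivial deformation of a moduli space of sheaves on a K3 surface with the same invariants $m$ and $v_0^2$.
\end{enumerate}
\end{thm}

So these moduli spaces give no new deformation type, either smooth or singular. We also obtain the following information on the category itself.

\begin{cor}[Corollary \ref{cor:K3}, Lemma \ref{lem:lattice} and Theorem \ref{thm:nonempty}]\label{cor:C}
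The category $\cD$ is a fibre of a smooth and proper family of categories over a smooth connected variety, whose fibres over a Zariski dense subset are derived categories of twisted K3 surfaces. The lattice $\tH(\cD,\Z)$ is isometric to the Mukai lattice of a K3 surface, and the integral Hodge conjecture holds for $\cD$.
\end{cor}

We use the hyperk\"ahler SYZ theorem, proved in recent preprints by Engel and Mauri \cite{EM} and by OpenAI \cite{OAI}. If one assumes that $M_\tau(v_0)\neq\emptyset$, then Theorem \ref{thm:A} does not depend on these preprints; see Remark \ref{rmk:dhmv}. We do not address the existence of stability conditions on a given $\cD$, or the geometry of moduli spaces on walls.

The proof starts from one smooth projective moduli space $M$ and studies $\cD$ through the relative Ext complex on $M\times M$. For K3 surfaces this point of view is due to Markman \cite{Mar1,Mar2,Mar3}, who expressed the diagonal through this complex and showed that its first cohomology sheaf is stable and hyperholomorphic. The idea of deforming a K3 category together with $M$, through the associated (co)monad, is due to Markman and Mehrotra \cite{MM}. Here we establish these properties without a K3 surface, and then use them to produce one. Lagrangian fibrations are also used to recognize manifolds of K3$^{[n]}$ type in \cite{DHMV,Betti}. For the singular moduli spaces we adapt the degeneration argument of Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}.

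\medskip
\noindent\textbf{Plan of the paper.} Section \ref{sec:prelim} collects definitions and quoted results. In Section \ref{sec:families} we show that $\cD$ follows every polarized deformation of $M$. In Section \ref{sec:stab} we construct a stability condition on each deformed category, and show that these are compatible with specialization. In Section \ref{sec:lagr} we prove that a Lagrangian fibration on $M$ forces the category to be a twisted K3 surface. Section \ref{sec:nonempty} treats non-emptiness, and Section \ref{sec:type} completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\section{Preliminaries on K3 categories and stability conditions}\label{sec:prelim}

The deformations we construct need not embed in the derived category of a variety. We therefore work with dg categories.

\subsection{K3 categories}
A \emph{K3 category} is a smooth, proper, idempotent complete, pretriangulated dg category $\cD$ over $\C$ with two properties. Its Serre bimodule is isomorphic to $\cD[2]$, and $\HH_*(\cD)$ has dimensions $1,22,1$ in degrees $-2,0,2$ and vanishes otherwise. Then $\HH_*(\cD)$ is a free $\HH^*(\cD)$-module generated by $\HH_2(\cD)$. The category of endofunctors has Serre functor $[4]$, so $\HH^*(\cD)$ is a Frobenius algebra with socle $\HH^4(\cD)$. We often use that a module over a smooth and proper dg algebra is perfect if and only if it is perfect over the base ring \cite{TV}.

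We write $(G,G')=-\chi(G,G')$. An object $G$ is \emph{simple} if $\Ext^{<0}(G,G)=0$ and $\Hom(G,G)=\C$. In that case $\Ext^1(G,G)$ is a symplectic vector space, so $(G,G)$ is even and at least $-2$. If $(G,G)=-2$, then $G$ is \emph{spherical}. Simple objects form a locally separated algebraic space, which is a countable union of open subspaces of finite type. The same holds in smooth and proper families \cite{TV}.

If $\cD\subset\Db(X)$ is a noncommutative K3 surface, then $\tH(\cD,\Z)$ is its topological K-group modulo torsion, with the pairing $-\chi$ and its weight two Hodge structure \cite{Per}. It is unimodular, because the Euler form of $X$ is unimodular and is block triangular for a semiorthogonal decomposition.

\subsection{Stability conditions}\label{sub:stab}
Stability conditions $\sigma=(\cP,Z)$ are numerical and have the support property with respect to all of $\Kn(\cD)$. We call $\sigma$ \emph{rational} if $Z$ takes values in $\Q[i]$. We call it \emph{generic for $v$} if the stable factors of all semistable objects of class $v$ have classes proportional to $v$. We use the following standard facts.
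\begin{itemize}
\item Walls for a given class are locally finite. The $\sigma$-stable objects of a given class stay stable on a common neighbourhood of $\sigma$ \cite[Section 9]{Bri}.
\item The map $\sigma\mapsto Z$ is a covering over the set of central charges which are given by a positive plane with negative definite complement and vanish on no class of square $-2$. The proof in \cite[Section 8]{Bri} only uses that stable objects have square at least $-2$.
\item The \emph{mass} of an object, that is, the sum of $|Z|$ over its Harder--Narasimhan factors, is subadditive in triangles \cite{Ike}.
\end{itemize}

\begin{defn}\label{def:moduli}
A stability condition on a noncommutative K3 surface \emph{admits moduli spaces} if it is a stability condition over $\operatorname{Spec}\C$ in the sense of \cite[Definition 21.15]{BLM}. In particular, semistable objects of a fixed class and phase form an open substack of finite type in the stack of objects.
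\end{defn}

This property depends only on the connected component of the stability manifold, and it holds on $\Stab^\dagger(\Ku(Y))$. It gives proper good moduli spaces $M_\tau(v)$, which carry a real divisor class $\ell_\tau$ that is positive on all curves \cite[Theorems 21.24, 21.25 and 22.2]{BLM}. Their stable loci are smooth \cite{Per}. By \cite[Corollary 1.3]{VP}, a non-projective Moishezon space with $\Q$-factorial log terminal singularities contains a curve $C$ such that $-[C]$ lies in the closed cone of curves. The existence of $\ell_\tau$ therefore gives the following.

\begin{lem}\label{lem:proj}
A connected component of $M_\tau(v)$ with $\Q$-factorial log terminal singularities is projective.
\end{lem}

\subsection{Twisted K3 surfaces and hyperk\"ahler manifolds}
Let $(S,\beta)$ be a twisted K3 surface. Suppose that all skyscraper sheaves are stable of the same phase for some stability condition, and that its central charge is given by a positive plane. Then it lies in the distinguished component $\Stab^\dagger(S,\beta)$ \cite{Bri,HMS}.

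\begin{thm}[\cite{Yos,BM,MZ,Sac}]\label{thm:twisted}
Let $v_0$ be a primitive algebraic Mukai vector on $(S,\beta)$ with $v_0^2\geq-2$, and let $\sigma\in\Stab^\dagger(S,\beta)$ lie on no wall for $mv_0$. Then there is a $\sigma$-stable object of class $v_0$. If $v_0^2>0$, then $M_\sigma(mv_0)$ is an irreducible projective symplectic variety, stable objects are dense in the corresponding stack, and:
\begin{enumerate}
\item for $m=1$, it is of K3$^{[n]}$ type and the Mukai map $v_0^\perp\to H^2(M_\sigma(v_0),\Z)$ is bijective;
\item for $(m,v_0^2)=(2,2)$, it has a symplectic resolution of OG10 type;
\item otherwise it is $\Q$-factorial and terminal, and is a locally trivial deformation of a moduli space of sheaves on a K3 surface with the same $m$ and $v_0^2$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:hk}
Let $M$ be a projective hyperk\"ahler manifold with $b_2=23$ and Beauville--Bogomolov form $q$.
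\begin{enumerate}
\item \textup{(\cite{Ver1,LL})} The Lie algebra $\mathfrak{so}(H^2(M,\R))$ acts on $H^*(M,\R)$ by derivations, and contains the Weil operators of all deformations of $M$.
\item \textup{(\cite{AV1,AV2})} Inside the closed positive cone, the nef cone is cut out by integral $(1,1)$-classes $x$ with $-N\leq q(x)<0$. The constant $N$ depends only on the deformation class.
\item \textup{(\cite[Theorem 1.2]{EM}, \cite{OAI})} A non-trivial nef line bundle $L$ with $q(L)=0$ has a power which defines a Lagrangian fibration.
\end{enumerate}
\end{thm}

\section{Complete families and their deformations}\label{sec:families}

Let $\cD$ be a K3 category. In this section we isolate the properties of a smooth projective moduli space which do not refer to a stability condition. We then show that they persist under deformation.

\begin{defn}
A \emph{complete family} in $\cD$ consists of a smooth connected projective variety $M$ of dimension $2n\geq4$ and a family $\cE=(E_p)_{p\in M}$ of simple objects, possibly twisted by a Brauer class on $M$. We require that the Kodaira--Spencer maps $\cT_{M,p}\to\Ext^1(E_p,E_p)$ are bijective, and that $\Ext^{\leq0}(E_p,E_{p'})=0$ for $p\neq p'$.
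\end{defn}

\subsection{The Ext complex}
Fix a complete family and a point $p_0\in M$, and put $r=2n-2$. Serre duality gives a symplectic form $\eta$ on $M$. The twisted line bundle $\det\RcHom(E_{p_0},\cE)$ has weight $-r$, so its trivializations form a $\mu_r$-gerbe over $M$ which carries $\cE$. We regard twisted sheaves as sheaves on this gerbe, and omit the twist from the notation. They have Chern characters in $H^*(M,\Q)$, with $c_1\in\frac1r\NS(M)$.

Consider the functor $\Phi$ and its left adjoint $\Psi$ given by
\[
\Phi(G)=\RcHom(\cE,G),\qquad \Psi(\cF)=\mathrm R\Gamma(M,\cE\otimes\cF)[2n].
\]
Write $\rho(G)=\operatorname{rk}\Phi(G)$ and $\xi(G)=c_1(\Phi(G))$. Then $\rho(E_p)=-r$ and $\xi(E_p)=0$. Let $\cR$ be the complex on $M\times M$ with fibres $\RHom(E_p,E_{p'})$, so that $\Phi\Psi$ has kernel $\cR[2n]$. Put $V=\cH^1(\cR)$ and $V_p=\cH^1(\Phi(E_p))$.

Away from the diagonal $\Delta$ we have $\cR=V[-1]$, with $V$ locally free of rank $r$. Near a point of $\Delta$, a minimal free complex representing $\cR$ has the form
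\begin{equation}\label{eq:monad}
\cO\xrightarrow{\ a\ }\cO^{2n}\xrightarrow{\ b\ }\cO ,
\end{equation}
in degrees $0,1,2$. The maps $a$ and $b$ vanish on $\Delta$, and their normal derivatives are Yoneda products with the Kodaira--Spencer class. Hence the entries of either map generate the ideal of $\Delta$. It follows that $\cH^0(\cR)=0$, that $\cH^2(\cR)=\cO_\Delta$, and that $V$ is reflexive. Likewise $V_p$ is reflexive, and $p$ is its only singular point.

\begin{lem}[cf.\ \cite{Mar1,Mar2}]\label{lem:diag}
Let $D=\mathbb P(\cT_M)$ be the exceptional divisor of the blow-up of $\Delta$, and let $\ell=\cO_D(D)$ be its tautological subbundle. Then $V|_{M\times M\setminus\Delta}$ extends to a vector bundle $\widetilde V$ on the blow-up with $\widetilde V|_D=\ell^\perp/\ell$. Moreover $c_{2n}(\cR[1])=[\Delta]$.
\end{lem}

\begin{proof}
On the blow-up, \eqref{eq:monad} gives a subbundle $\cO(D)\subset\cO^{2n}$ and a quotient bundle $\cO(-D)$. Let $\widetilde V$ be the middle cohomology. It is the torsion-free quotient of $\cH^1$ of the pull-back of $\cR$, so it is globally defined. The torsion of $\cH^1$ is $\cO_D(D)$, and $\cH^2=\cO_D$. Hence the pull-back of $\cR[1]$ has total Chern class $c(\widetilde V)(1-D^2)$, and its $c_{2n}$ is $-D^2c_r(\widetilde V)$. On a fibre $\mathbb P^{2n-1}$ of $D$ with hyperplane class $\zeta=-D$, we have $c(\ell^\perp/\ell)=(1-\zeta^2)^{-1}$. Thus $-D^2c_r(\widetilde V)$ pushes forward to $[\Delta]$.
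\end{proof}

\subsection{Cohomology}
We use the functoriality of Hochschild homology \cite{CW,Shk}. Together with the HKR isomorphism, $\Phi$ induces a map
\[
\theta\colon\HH_*(\cD)\to H^*(M,\C).
\]
It sends $\HH_k$ to $\bigoplus_{i-j=k}H^{i,j}$, and the class of $G$ to $\ch\Phi(G)$. (To avoid the gerbe, one can pull back to a smooth projective generically finite cover of it, and then project to $H^*(M,\C)$.) Let $\theta'$ be the analogous map for $\cD^{\mathrm{op}}$. Then $\ch(\cR)$ is the image under $\theta\otimes\theta'$ of the class of the diagonal bimodule, and that class is a non-degenerate tensor.

Let $\iota\colon\HH^*(\cD)\to\Ext^*(\cE,\cE)$ be the natural ring homomorphism. A class $x\in\Ext^2(\cE,\cE)$ acts on $\cR$ through either factor, giving $x_1,x_2\in\Ext^2(\cR,\cR)$. Define
\[
\lambda(x)=\tr\bigl((x_1-x_2)|_{M\times p_0}\bigr)\in H^2(M,\cO_M).
\]

\begin{prop}\label{prop:coh}
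\begin{enumerate}
\item The variety $M$ is hyperk\"ahler and has no odd cohomology. The projection $c\colon\HH_*(\cD)\to H^0(M,\C)\oplus H^2(M,\C)$ of $\theta$ is bijective. In particular $b_2(M)=23$.
\item The counit $\Psi\Phi\to\mathrm{id}$ has a section.
\item We have $\Ext^3(\cE,\cE)=0$ and $\ker\lambda=\iota(\HH^2(\cD))$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:diag}, the ring $H^*(M,\C)$ is generated by the homogeneous components of the elements of $\operatorname{im}\theta$. So the odd cohomology vanishes and $H^{*,0}(M)=\C[\eta]$. By \cite[Proposition A.1]{HNW}, $M$ is hyperk\"ahler. Since $c(E_p)=(-r,0)$, it also follows that $c$ is surjective. Thus $h^{1,1}(M)\leq21$, and $c$ maps $\HH_{-2}$ onto $H^{0,2}$.

The kernel of $\iota$ is an ideal. If it were non-zero, it would contain $\HH^4$. Then $\theta$ would vanish on $\HH^4\cdot\HH_2=\HH_{-2}$, which is not the case. So $\iota$ is injective. The map $\Hom(\mathrm{id},\Psi\Phi)\to\Hom(\mathrm{id},\mathrm{id})$ is Serre dual to
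\[
\iota\colon\HH^4(\cD)\to\Ext^4(\Psi\Phi,\mathrm{id})=\Ext^4(\cE,\cE).
\]
It is therefore surjective, which proves (2).

The complex $\RcHom(\cE,\cE)$ has cohomology sheaves $\cO_M,\cT_M,\cO_M$. Hence $\Ext^3(\cE,\cE)=0$ and $\dim\Ext^2(\cE,\cE)\leq h^{1,1}(M)+2\leq23$. By naturality, $\lambda$ vanishes on the $22$-dimensional space $\iota(\HH^2)$. On the other hand $\lambda(\bar\eta\cdot\mathrm{id})=-r\bar\eta\neq0$. This proves (3) and shows that $h^{1,1}(M)=21$, which completes (1).
\end{proof}

\subsection{Deformations}

\begin{prop}\label{prop:def}
Let $h$ be an ample class on $M$. There are a smooth connected pointed variety $(T,0)$, a polarized deformation $M_T\to T$ of $(M,h)$, a smooth and proper $T$-linear category $\cD_T$, and a twisted family $\cE_T$ over $M_T$, such that:
\begin{enumerate}
\item every fibre $(\cD_t,M_t,\cE_t)$ is a K3 category with a complete family, and the fibre over $0$ is $(\cD,M,\cE)$;
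\item the local period maps from $T$ to the period domain of $h^\perp$ are submersions.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a versal polarized deformation of $(M,h)$ over a smooth affine variety $T_1$. After an \'etale base change, the point $p_0$ and the $\mu_r$-gerbe extend over $T_1$. The twisted derived category of the family has a generator $W$, whose endomorphism dg algebra $\sB_{T_1}$ is smooth and proper over $T_1$. We take a cofibrant model of it, with fibre $\sB$ at $0$.

By Proposition \ref{prop:coh}(2), the object $\Psi(W|_M)$ generates $\cD$. Let $\sA$ be its endomorphism dg algebra. Then $\Psi$ is induction along a homomorphism $\sB\to\sA$, which we may assume to be a semi-free extension. As a $\sB$-bimodule, $\sA$ corresponds to $\cR[2n]$.

\textbf{Step 1: formal deformation.} Let $(R,\fm)$ be the completed local ring of $T_1$ at $0$, and put $R_k=R/\fm^{k+1}$. Suppose that $\sB\to\sA$ has been lifted to $\sB_{R_k}\to\sA_k$, with the same free generators. Lift the differential to a derivation $\tilde d$ over $R_{k+1}$ extending the differential of $\sB_{R_{k+1}}$. Then $\tilde d^2$ defines a class
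\[
o\in H^2\Der_\sB(\sA,\sA)\otimes\fm^{k+1}/\fm^{k+2}.
\]
If $o=0$, we can correct $\tilde d$ to a differential. We treat the components of $o$ one at a time.

Derivations are bimodule maps from the kernel of $\sA\otimes_\sB\sA\to\sA$. This gives an exact sequence
\[
\HH^2(\cD)\xrightarrow{\ \iota\ }\Ext^2(\cE,\cE)\to H^2\Der_\sB(\sA,\sA)\to\HH^3(\cD)=0.
\]
So $o$ is the inner derivation of some $x\in\Ext^2(\cE,\cE)$. Regarded as a map of $\sB$-bimodules, it is $\pm(x_1-x_2)\in\Ext^2(\cR,\cR)$. This last class is the obstruction to lifting the bimodule $\sA_k$, or equivalently the corresponding twisted complex $\cR_k$. Its trace on $M\times p_0$ is $\pm\lambda(x)$, and is the obstruction to lifting $\det(\cR_k|_{M_{R_k}\times p_0})$ \cite{HT}. This determinant is an untwisted line bundle which is trivial on $M$. It is therefore trivial, as $H^1(\cO_M)=0$, and so it lifts. Thus $\lambda(x)=0$, and $o=0$ by Proposition \ref{prop:coh}(3).

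In the limit we obtain $\sB_R\to\sA_R$. The complex $\sA_R$ is complete and its reduction has finite-dimensional cohomology, so it is perfect over $R$.

\textbf{Step 2: smoothness and the Serre functor.} Let $P$ be an $\sA_R$-bimodule which is perfect over $R$, with reduction $P_0$. The complex of bimodule maps $\RHom(\sA_R,P)$ is complete and has reduction $\RHom(\sA,P_0)$, so it is perfect over $R$. Hence every map $\sA\to P_0$ lifts as soon as $\Ext^1(\sA,P_0)=0$.

For $P=\sA_R^\vee[-2]$ this group is $\HH^1(\cD)=0$, so the Calabi--Yau isomorphism lifts. For $P=\sA_R\otimes^{\mathrm L}_{\sB_R}\sA_R$ it is $\Ext^1(\mathrm{id},\Psi\Phi)=\Ext^3(\cE,\cE)^\vee=0$, so the section of the counit lifts. By Nakayama's lemma, $\sA_R$ is a direct summand of this bimodule. The bimodule is perfect because $\sB_R$ is smooth. Hence $\sA_R$ is smooth.

\textbf{Step 3: algebraization.} By Popescu's theorem, $R$ is a filtered colimit of smooth $\cO(T_1)$-algebras. By \cite{Toe}, the smooth and proper algebra $\sA_R$ descends to one of them, say $\cO(T)$. So do the Calabi--Yau isomorphism and the kernel of the induction functor, since they are finitely presented data. This gives $\cD_T$ and $\cE_T$, and (2) holds.

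The Hochschild homology of $\cD$ sits in even degrees, so its dimensions are constant near $0$. The vanishing of negative Ext groups is an open condition. The trace map $\cH^2(\cR_T)\to\cO_{\Delta_T}$ is an isomorphism over $0$, hence over a neighbourhood of $0$. There the objects are simple, there are no morphisms between distinct ones, and the Kodaira--Spencer maps are injective. They are bijective because the Euler form is constant. Shrinking $T$ gives (1).
\end{proof}

\begin{cor}\label{cor:euler}
The class $\ch(\cR)$ is invariant under the diagonal action of $\mathfrak{so}(H^2(M,\R))$. The component of $\ch_2(\cR)$ in $H^2\otimes H^2$ is the inverse of a non-zero rational multiple $q$ of the Beauville--Bogomolov form, and
\begin{equation}\label{eq:euler}
(G,G')=\tfrac1r\rho(G)\rho(G')+q(\xi(G),\xi(G')).
\end{equation}
\end{cor}

\begin{proof}
The class $\ch(\cR)$ stays algebraic over $T$, so it is killed by the Weil operators of the $M_t$. These span $\mathfrak{so}(h^\perp)$. Now apply Proposition \ref{prop:def} to a fibre of Picard rank at least two, with a second polarization $h'$. The algebras $\mathfrak{so}(h^\perp)$ and $\mathfrak{so}(h'^\perp)$ generate $\mathfrak{so}(H^2)$, which proves invariance. The component in $H^2\otimes H^2$ is non-zero by Proposition \ref{prop:coh}(1), applied to $\cD$ and $\cD^{\mathrm{op}}$. So it has the stated form.

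Enlarge the family $\cE$ by an isolated point carrying $G$ in the first factor, and by one carrying $G'$ in the second. The Chern character of the resulting Ext complex still factors through $\HH_*(\cD)$, so it has rank at most $24$ as a tensor. Its part of degree at most $2$ in each factor is the $25\times25$ matrix
\[
\begin{pmatrix}-r&0&\rho(G')\\0&q^{-1}&\xi(G')\\ \rho(G)&-\xi(G)&\chi(G,G')\end{pmatrix}.
\]
The vanishing of its determinant is \eqref{eq:euler}.
\end{proof}

Let $\Gamma\to M$ be a smooth projective curve. We can untwist $\cE|_\Gamma$ and set $G_\Gamma=\mathrm R\Gamma(\Gamma,\cE|_\Gamma)$. Riemann--Roch gives
\begin{equation}\label{eq:curve}
q(\xi(G_\Gamma),x)=x\cdot\Gamma\qquad\text{for all }x\in H^2(M,\R).
\end{equation}
Hence $c=(\rho,\xi)$ identifies $\Kn(\cD)_\Q$ with $\Q\oplus\NS(M)_\Q$. In particular, numerically equivalent objects have the same class in $\HH_0(\cD)$.

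\begin{lem}\label{lem:semireg}
Let $T'\to T$ be a morphism from a smooth variety, and let $F$ be a simple object in a fibre of $\cD_{T'}$. If $\xi(F)$ stays of type $(1,1)$ along $T'$, then the space of simple objects is smooth over $T'$ at $F$.
\end{lem}

\begin{proof}
Let $o\in\Ext^2(F,F)$ be the obstruction to extending a deformation of $F$ across a small extension. Then $\tr\Phi(o)$ is the obstruction to extending the corresponding deformation of $\det\Phi(F)$. The $r$-th power of this determinant is untwisted and extends uniquely over the germ of $T'$. So $\tr\Phi(o)=0$. But $\tr\circ\,\Phi$ is the composite $\Ext^2(F,F)\to\HH_{-2}(\cD)\to H^{0,2}(M)$. The first map is bijective by Serre duality, and the second by Proposition \ref{prop:coh}(1).
\end{proof}

\section{The stability condition of a complete family}\label{sec:stab}

We keep a complete family $M$ in a K3 category $\cD$, and fix a rational ample class $h$. The aim of this section is to prove the following theorem and to study its behaviour in families.

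\begin{thm}\label{thm:sigma}
There is a stability condition $\sigma_h$ on $\cD$ with central charge $Z=\rho+i\,q(h,\xi)$ for which every $E_p$ is stable of phase $1$.
\end{thm}

\subsection{Slope stability of the Ext sheaves}

\begin{lem}\label{lem:V}
Let $W\subset V$ be a saturated subsheaf of rank $k$ with $0<k<r$, and write $c_1(W)=\xi_1\boxplus\xi_2$. Then $(\xi_1+\xi_2)\cdot h^{2n-1}<0$. In other words, $V$ is slope stable for $h\boxplus h$.
\end{lem}

\begin{proof}
Let $L=(\det W)|_\Delta$, an untwisted line bundle of class $\xi_1+\xi_2$. The leading term along $D$ of the rational map $\det W\to\bigwedge^k\widetilde V$ is a non-zero map
\[
s\colon L\to\textstyle\bigwedge^k(\ell^\perp/\ell)\otimes\ell^{j}
\]
on $\mathbb P(\cT_M)$, for some $j\in\Z$. Its values are decomposable.

The direct image on $M$ of the target is associated with $\cT_M$ by a representation of $\mathrm{Sp}_{2n}$. So the Ricci-flat metric in the class $h$ makes it Hermite--Einstein of slope zero. If $\deg L\geq0$, then $s$ is parallel by Bochner's formula. The holonomy group is $\mathrm{Sp}(n)$, so $s$ is invariant under $\mathrm{Sp}_{2n}$ on each fibre. Its value at a point $[\ell]$ then defines a $k$-dimensional subspace of $\ell^\perp/\ell$ which is preserved by the stabilizer of $\ell$. This is impossible, since the stabilizer acts irreducibly through $\mathrm{Sp}_r$.
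\end{proof}

\begin{prop}\label{prop:Vp}
Every $V_p$ is slope stable for $h$. The form $q$ is a positive multiple of the Beauville--Bogomolov form.
\end{prop}

\begin{proof}
The untwisted reflexive sheaf $\cEnd(V)$ is polystable by Lemma \ref{lem:V}; this can be checked on a finite cover of the gerbe \cite[Section 3.2]{HL}. Give $M\times M$ the product of the hyperk\"ahler metrics of class $h$. The first two Chern classes of $\cEnd(V)$ are $\mathrm{SU}(2)$-invariant by Corollary \ref{cor:euler}. By Verbitsky's theorem \cite{Ver2}, it has a Hermitian metric off $\Delta$ with $\mathrm{SU}(2)$-invariant curvature. Restricting, we get a metric on $\cEnd(V_p)$ over $M\setminus\{p\}$ whose curvature $F$ is $\mathrm{SU}(2)$-invariant. In particular $\sum_iF_{i\bar i}=0$ in any unitary frame.

We claim that $F$ is square integrable. Let $\omega$ be the K\"ahler form, and consider the closed form $\Theta=\tr(F\wedge F)\wedge\omega^{2n-3}$. Take a unitary frame with $e_2=Je_1$. Invariance gives $F_{2\bar2}=-F_{1\bar1}$. The restriction of $\Theta$ to $e_1^\perp$ is therefore a positive multiple of
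\[
\sum_{i,j\geq2}|F_{i\bar j}|^2-\Bigl|\sum_{i\geq2}F_{i\bar i}\Bigr|^2=\sum_{i,j\geq2}|F_{i\bar j}|^2-|F_{2\bar2}|^2\geq0 .
\]
So $\Theta$ is a closed positive current of bidimension $(1,1)$ outside a point. Such a current has finite mass \cite{Har}. Since $\Theta\wedge\omega$ is a multiple of $|F|^2\omega^{2n}$, the claim follows. By \cite[Theorem 3]{BS}, the sheaf $\cEnd(V_p)$ is polystable.

Let $W\subset V_p$ be saturated of non-negative degree. Then $\mathcal Hom(V_p,W)$ is a direct summand of $\cEnd(V_p)$. Taking the partial trace of a retraction shows that $W$ is a direct summand of $V_p$. So it is enough to prove that the stalk of $V_p$ at $p$ is indecomposable.

Over the local ring $(\cO,\fm)$ at $p$, this stalk is $K/a(\cO)$, where $K=\ker(b\colon\cO^{2n}\to\fm)$. We have $\Ext^3(\C,\cO)=\Ext^2(\C,\cO)=0$, because $2n\geq4$. Hence an endomorphism $e$ of the stalk lifts to $K$, and then extends to an endomorphism $\phi$ of $\cO^{2n}$. On $\fm$ it induces multiplication by some $g\in\cO$. Thus $\phi-g$ has image in $K\subset\fm\cO^{2n}$. By the Artin--Rees lemma, $e-g(p)$ is nilpotent on $V_p/\fm V_p$. So there are no non-trivial idempotents.

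For the last assertion, choose disjoint general complete intersection curves $\Gamma,\Gamma'$ such that $\cEnd(V_p)|_\Gamma$ is semistable for general $p\in\Gamma'$. Bogomolov's inequality on $\Gamma\times\Gamma'$ gives
\[
q^{-1}([\Gamma],[\Gamma'])=-\int_{\Gamma\times\Gamma'}\ch_2(V)\geq0 .
\]
The dual of the Beauville--Bogomolov form is positive on $h^{2n-1}$, so the multiple is positive.
\end{proof}

\subsection{Construction of the stability condition}
Put $\deg G=\xi(G)\cdot h^{2n-1}$, which is a positive multiple of $q(h,\xi(G))$. Call a coherent sheaf \emph{positive} if it has no non-zero map to a slope stable reflexive sheaf of degree $\leq0$. The torsion-free quotient of a positive sheaf is zero or has positive degree.

\begin{lem}\label{lem:monad}
\begin{enumerate}
\item If $\cF$ is a coherent torsion sheaf, then $\Phi\Psi(\cF)$ lies in degrees $\leq0$, and its $\cH^0$ is positive.
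\item If $\Phi(G)$ is supported in codimension at least two, then $G=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $\Phi\Psi$ is an extension of $\cO_\Delta[2n-2]$ by $V[2n-1]$. So $\Phi\Psi(\cF)$ lies in degrees $\leq0$ if $\cF$ is torsion, and in degrees $\leq-1$ if $\cF$ is supported in codimension at least two. Now $\Phi(G)$ is a direct summand of $\Phi\Psi\Phi(G)$. In the situation of (2) this forces $\Phi(G)=0$, and then $G=0$ by Proposition \ref{prop:coh}(2).

Let $\cG$ be stable and reflexive of degree $\leq0$. By adjunction, $\Hom(\Phi\Psi(\cF),\cG)=\Hom(\cF,\cG')$, where $\cG'$ is a perfect complex with fibres $\RHom(\Phi(E_p),\cG)$. Since $\Ext^{\leq1}(\cO_p,\cG)=0$, these fibres lie in degrees $\geq-1$. Degree $-1$ occurs only if $\Hom(V_p,\cG)\neq0$. By Proposition \ref{prop:Vp} this means $\cG\cong V_p$, which holds for at most one $p$. So $\cG'$ is locally a complex of vector bundles starting in degree $-1$, whose first map is fibrewise injective outside a point. The cokernel of this map is torsion-free. Hence $\Hom(\cF,\cG')=0$.
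\end{proof}

\begin{prop}\label{prop:t}
There is a bounded t-structure on $\cD$ with
\[
\cD^{>0}=\{G:\ \Phi(G)\text{ lies in degrees }\geq0\text{ and }\cH^0\Phi(G)\text{ is torsion-free}\}.
\]
If $G\in\cD^{\leq0}$, then $\Phi(G)$ lies in degrees $\leq0$ and $\cH^0\Phi(G)$ is positive.
\end{prop}

\begin{proof}
Extend $\Phi$ and $\Psi$ to colimit-preserving functors between $\operatorname{Ind}\cD$ and quasi-coherent complexes. Consider the t-structure on $\operatorname{Ind}\cD$ generated by the objects $\Psi(\cF)$, for $\cF$ coherent and torsion. Let $G'\to G\to G''$ be the truncation triangle of some $G\in\cD$, and let $P'\to P\to P''$ be its image under $\Phi$. By Lemma \ref{lem:monad}(1), $P'$ lies in degrees $\leq0$ and has no non-zero map to a stable reflexive sheaf of degree $\leq0$.

Let $j$ be the inclusion of the generic point of $M$, and consider the triangle
\[
P''_{\mathrm{tors}}\to P''\to j_*j^*P''.
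\]
The first term is the colimit of the complexes $\RcHom(\cO_Y,P'')$ over all effective divisors $Y$. We have $\Hom(\cF[i],P'')=0$ for all coherent torsion $\cF$ and all $i\geq0$. So $P''_{\mathrm{tors}}$ lies in degrees $>0$.

Suppose that $\cH^{-i}(j^*P'')\neq0$ for some $i>0$. Then $j^*P''$ has a summand $K[i]$, where $K$ is a non-zero sheaf on the generic point. The map $j_*K[i]\to j_*j^*P''$ lifts to $P''$, so $j_*K[i]$ is a summand of $P''=\Phi(G'')$. The unit $P''\to\Phi\Psi(P'')$ is split injective, and hence so is the unit $j_*K\to\Phi\Psi(j_*K)$. But the generic point is affine, so $\Phi\Psi(j_*K)$ lies in degrees $\leq2-2n<0$. This is a contradiction.

Therefore $P''$ lies in degrees $\geq0$, and $\cH^0(P'')$ is torsion-free. We get an exact sequence
\begin{equation}\label{eq:trunc}
0\to\cH^0(P')\to\cH^0(P)\to\cH^0(P'')\to0,
\end{equation}
and the other non-zero cohomology sheaves of $P'$ and $P''$ are cohomology sheaves of $P$. So $P'$ and $P''$ are bounded and coherent. Since $\cD$ is smooth and is generated by the image of $\Psi$, the objects $G'$ and $G''$ lie in $\cD$. The remaining assertions, including boundedness, follow from this description.
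\end{proof}

Let $\cA$ be the heart of this t-structure. For $G\in\cA$, the complex $\Phi(G)$ lies in degrees $-1$ and $0$, with $\cH^{-1}$ torsion-free and $\cH^0$ positive.

\begin{lem}\label{lem:pair}
There is a torsion pair $(\cA_1,\cA_2)$ in $\cA$ such that $\rho<0$ on the non-zero objects of $\cA_1$, and $\deg>0$ on the non-zero objects of $\cA_2$. Moreover $E_p[2]\in\cA_1$.
\end{lem}

\begin{proof}
The family $\cE[2]$ is complete in $\cD^{\mathrm{op}}$, and its functor is $G\mapsto\Phi(G)^\vee$. So Proposition \ref{prop:t} gives a second t-structure on $\cD$. Its aisle $\cU$ consists of the $G$ for which $\Phi(G)^\vee$ lies in degrees $\geq0$ and has torsion-free $\cH^0$. Clearly $\cD^{\leq0}\subset\cU$. If $G\in\cU$, dualizing shows that $\cH^i\Phi(G)$ is supported in codimension at least two for $i\geq1$. By \eqref{eq:trunc} and Lemma \ref{lem:monad}(2), it follows that $\cU\subset\cD^{\leq1}$. Hence $\cA_1=\cA\cap\cU[1]$ and $\cA_2=\cA\cap\cU^\perp[1]$ form a torsion pair, and $E_p[2]\in\cA_1$.

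If $G\in\cA_1$, then $\cH^0\Phi(G)$ is supported in codimension at least two, so $\rho(G)\leq0$. If $G\in\cA_2$, then $\cH^{-1}\Phi(G)$ is the dual of a positive sheaf, so $\deg G\geq0$. In either case, equality forces $\Phi(G)$ to be supported in codimension at least two, and then $G=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
Let $\cY\subset\cA$ consist of the objects all of whose subobjects have $\rho\geq0$. Then $\cY\subset\cA_2$. Let $\cX\subset\cA$ consist of the objects with no non-zero map to $\cY$.

If $G'\subset G$ in $\cA$, then $\cH^{-1}\Phi(G')\subset\cH^{-1}\Phi(G)$. So $\rho(G')$ and $\deg G'$ are bounded below in terms of $G$. Choose $G'\subset G$ with $(\rho,\deg)$ lexicographically minimal. Then $G/G'\in\cY$. Also $G'\in\cX$, because the kernel of a non-zero map from $G'$ to an object of $\cY$ would contradict minimality. Thus $(\cX,\cY)$ is a torsion pair. The same construction shows that $\rho<0$ on the non-zero objects of $\cX$.

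Let $\cB=\langle\cY,\cX[-1]\rangle$ be the tilted heart. Then $\rho\geq0$ on $\cB$, and a non-zero object with $\rho=0$ lies in $\cY$ and has positive degree. So $-\deg+i\rho$ is a stability function on $\cB$ with discrete image.

The category $\cB$ is noetherian. To see this, it suffices to bound increasing chains of subobjects $K\subset G$ with $\rho(K)=0$. Such a $K$ lies in the maximal subobject $G_\cY\in\cY$ of $G$. The quotient $G_\cY/K$ is again in $\cY$, so $\deg K\leq\deg G_\cY$, and the chain stops. Hence Harder--Narasimhan filtrations exist. The kernel of the central charge is negative definite, by \eqref{eq:euler} and Proposition \ref{prop:Vp}. Stable objects have square at least $-2$, and their masses are bounded below. This gives the support property.

Now let $0\to F\to E_p[1]\to F'\to0$ be exact in $\cB$, with $F$ and $F'$ non-zero. In $\cA$ we get an exact sequence $0\to Y\to F[1]\to E_p[2]$ with $Y\in\cY$. Let $I$ be the image of the last map. Since $\cH^{-1}\Phi(I)\subset V_p$, we have $\deg I\geq0$, and so $\deg F=-\deg Y-\deg I\leq0$. Suppose that equality holds. Then $Y=0$, the sheaf $\cH^0\Phi(I)$ is supported in codimension at least two, and $\cH^{-1}\Phi(I)$ has rank $0$ or $r$. Thus $F$ or $F'$ has central charge zero, which is impossible. So $E_p[1]$ is stable. Rescaling $\deg$ and rotating gives $\sigma_h$.
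\end{proof}

\subsection{Specialization}

\begin{lem}\label{lem:unique}
Let $(\cP,Z)$ and $(\cP',Z')$ be stability conditions for which every $E_p$ is stable of phase $1$. If $\Im Z=\Im Z'$, then $\cP(0,1]=\cP'(0,1]$. In place of the support property, it suffices that $\cP(1)$ and $\cP'(1)$ have finite length.
\end{lem}

\begin{proof}
If $G\in\cP(0,1]$, then $\RHom(E_p,G)$ lies in degrees $1$ and $2$ for all but finitely many $p$. If $G\in\cP(1)$, it lies in degree $1$ for all but finitely many $p$. By Lemma \ref{lem:monad}(2), we have $\rho<0$ on the non-zero objects of $\cP(1)$. The same holds for $\cP'$.

Let $G\in\cP(\leq1)$, and let $G^j$ be its cohomology objects for the heart $\cP'(0,1]$. For all but finitely many $p$, the spectral sequence from $\Ext^i(E_p,G^j)$ to $\Ext^{i+j}(E_p,G)$ degenerates, and $\Ext^{\leq0}(E_p,G)=0$. By Lemma \ref{lem:monad}(2), $G^j=0$ for $j\leq-2$. Thus $\cP(\leq1)\subset\cP'(\leq2)$, and symmetrically. Taking orthogonals gives $\cP'(>1)\subset\cP(>0)$.

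Now consider the triangle $G'\to G\to G''$ with $G'\in\cP'(1,2]$ and $G''\in\cP'(\leq1)$. The inclusions above give $G'\in\cP(0,1]$. Hence $\Im Z(G')=0$, and $G'\in\cP(1)\cap\cP'(2)$. The sign of $\rho$ shows that $G'=0$. So $\cP(\leq1)\subset\cP'(\leq1)$, and we conclude by symmetry.
\end{proof}

The next proof is a version of Langton's argument \cite{Lan}. Deformations of stability conditions to generic fibres are also the subject of work announced by Li, Macr\`i, Perry, Stellari and Zhao.

\begin{prop}\label{prop:langton}
Let $\cD_R$ be smooth and proper over $R=\C[[t]]$, and put $K=\C((t))$. Let $\sigma$ be a rational stability condition on the special fibre. Call an object of $\cD_K$ semistable of phase $\phi$ if it extends to some $G\in\cD_R$ whose reduction $G_0$ is $\sigma$-semistable of phase $\phi$. This defines a slicing of $\cD_K$.
\end{prop}

\begin{proof}
The required vanishing of morphisms follows from semicontinuity. Given $G\in\cD_R$, we construct a Harder--Narasimhan filtration of $G_K$ whose phases lie between the extremal phases of $G_0$. The possible masses form a discrete set, so we can argue by induction on the mass of $G_0$. If $G_0=0$, then $G=0$.

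Let $F'\to G_0\to F''$ be the triangle in which $F''$ is the factor of least phase $\phi$. Let $G^{(1)}$ be the fibre of the composite $G\to G_0\to F''$. Its reduction sits in a triangle $F''\to G^{(1)}_0\to F'$, and the map $G^{(1)}_0\to G_0$ factors through $F'$. So neither the mass nor the range of phases increases. Moreover, the part of $G_0^{(1)}$ of phase $\phi$ is a quotient of $F''$.

Iterate this construction. If the mass drops, we are done by induction. Otherwise only finitely many values of $\phi$ and $Z(F'')$ can occur. After finitely many steps all the maps between the successive objects $F''$ are isomorphisms, and hence so are those between the objects $F'$. Replace $G$ by the object at that stage, and let $G'$ be the homotopy limit of the $G^{(k)}$. It is $t$-adically complete with reduction $F'$. So it is perfect over $R$, and lies in $\cD_R$. The cone of $G'\to G$ has reduction $F''$, and the induction hypothesis applies to $G'$.

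We have obtained a slicing of the full triangulated subcategory of $\cD_K$ formed by the objects which extend over $R$. A category with a bounded t-structure is idempotent complete \cite{LC}. So this subcategory is all of $\cD_K$.
\end{proof}

Applying this over the rings $\C[[t^{1/k}]]$, we get an \emph{induced slicing} over the algebraic closure $\bar K$.

\begin{cor}\label{cor:const}
Consider a family of K3 categories with complete families over a smooth connected curve $C$. Let $Z$ be a $\Q[i]$-valued linear form in $(\rho,\xi)$ which is flat over $C$. Let $\sigma_0,\sigma_1$ be stability conditions with central charge $Z$ on the fibres over $0,1\in C$, for which all the $E_p$ are stable of phase $1$. Identify the algebraic closures of the completions of $\C(C)$ at $0$ and $1$ with a single field $\bar K$ over $\C(C)$. Then $\sigma_0$ and $\sigma_1$ induce the same slicing of $\cD_{\bar K}$.
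\end{cor}

\begin{proof}
The identification exists because the two fields have the same transcendence degree over $\C(C)$. Both slicings have central charge $Z$, and their slices have finite length since $Z$ is discrete. For $p\in M(\bar K)$, the object $E_p$ has a stable reduction. A non-zero subobject of the same phase has a semistable reduction which maps non-trivially, hence onto, that of $E_p$. Comparing masses shows that $E_p$ is stable for both slicings. Now apply Lemma \ref{lem:unique}, using an abstract isomorphism $\bar K\cong\C$.
\end{proof}

\section{Lagrangian fibrations and twisted K3 surfaces}\label{sec:lagr}

In this section we recover a K3 surface from a Lagrangian fibration on $M$. We then show that such fibrations occur densely in our deformations.

\begin{thm}\label{thm:lagr}
If $M$ has a Lagrangian fibration $M\to B$, then there is an equivalence $\cD\cong\Db(S,\beta)$ with a twisted K3 surface, under which $\sigma_h\in\Stab^\dagger(S,\beta)$.
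\end{thm}

\begin{proof}
Let $f$ be the pull-back of an ample class on $B$. The smooth fibres are abelian varieties, and their class is proportional to $f^n$.

\textbf{Step 1: $V$ on a product of fibres.} Let $A',A$ be two general fibres. Then $V|_{A'\times A}$ is slope semistable. Otherwise, the relative Harder--Narasimhan filtration over $B\times B$ would give a saturated $W\subset V$ with $(\xi_1+\xi_2)f^nh^{n-1}>0$, that is, with $q(\xi_1+\xi_2,f)>0$. This contradicts Lemma \ref{lem:V} for the ample class $f+\epsilon h$ with $\epsilon$ small.

Take the element of $\mathfrak{so}(\langle h,f\rangle)$ which has eigenvalue $1$ on $f$. The class $(f^n\boxtimes f^n)(h\boxplus h)^{2n-2}$ has only positive weights for it. So this class pairs to zero with the invariant class $\ch_2(V)$.

Multiplication by $r$ kills $H^2(A,\mu_r)$. Hence the pull-back $\cE_A$ of $\cE$ along $A\xrightarrow{r}A\subset M$ is untwisted, and likewise for $A'$. The corresponding pull-back of $V$ is a semistable bundle on $A'\times A$, with $c_1=0$ and with $\ch_2$ of degree zero. By \cite[Theorem 2]{Sim}, it is an iterated extension of numerically trivial line bundles.

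\textbf{Step 2: a stable object of square zero.} For $L\in\operatorname{Pic}^0(A)$, put
\[
G_L=\mathrm R\Gamma(A,\cE_A\otimes L)\in\cD .
\]
By Step 1, the support of $\Phi(G_L)$ misses $A'$ for all but finitely many $L$.

On the other hand, $G_L\neq0$ for infinitely many $L$. Otherwise, for $p\in A$, the Fourier--Mukai transform of $\RcHom(E_p,\cE_A)$ would have finite support. This complex would then have locally free cohomology sheaves, whereas its $\cH^2$ is a non-zero sheaf of finite length. Finally, if $G_L\neq0$, then the support of $\Phi(G_L)$ meets $A$, by adjunction and because $\Hom(G_L,G_L)\neq0$.

So we can choose $L$ such that the support of $\Phi(G_L)$ meets $A$ and misses $A'$. By \eqref{eq:trunc}, $\Phi$ sends the $\cA$-cohomology objects of $G_L$ to the cohomology sheaves of $\Phi(G_L)$, which are torsion. These objects lie in $\cY$ and have $\rho=0$, so they are $\sigma_h$-semistable. Since $\cH^{-1}\Phi$ is torsion-free on $\cA$, their stable factors are sent to subquotients of these sheaves. We obtain a stable object $Q$ such that $\Phi(Q)$ is a sheaf whose support meets $A$ and does not dominate $B$.

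There are only countably many spherical objects. Taking $A$ very general, we may therefore assume that $Q$ is not spherical, so that $q(\xi(Q))\geq0$. As $\xi(Q)$ is the class of a vertical divisor, $q(\xi(Q),f)=0$. The Hodge index theorem now gives $(Q,Q)=0$.

Let $\sigma=(\cP,Z)$ be a small general rational perturbation of $\sigma_h$, for which $Q$ is stable and all the $E_p$ are stable of phase $1$. Replace $Q$ by a semistable object of the same phase $\phi$ whose class $w$ is the smallest possible positive multiple of $[Q]$. Then all $\sigma$-semistable objects of class $w$ are stable.

\textbf{Step 3: the moduli space of $Q$.} Let $\cN$ be the connected component of the space of simple objects which contains $Q$. By Lemma \ref{lem:semireg} it is smooth of dimension two, and it has a nowhere vanishing $2$-form. Let $S\subset\cN$ be the set of stable objects of phase $\phi$. Corollary \ref{cor:const}, applied to a constant family, gives the following.
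\begin{itemize}
\item[$(*)$] Let $C^\circ\to\cN$ be a smooth connected curve which meets $S$. At every point of the completion of $C^\circ$, the generic member has a limit in $S$, after a ramified cover.
\end{itemize}

We show that $S$ is open. Let $U\subset\cN$ be a connected open subspace of finite type which meets $S$, and let $G\in U\setminus S$. By $(*)$ and semicontinuity, $G$ has non-zero maps to and from an object of $S$. So there are stable factors $F^\pm$ of $G$, of extremal phases $\phi^+\geq\phi\geq\phi^-$, with non-zero maps $F^+\to G\to F^-$. They are not isomorphic, since $G$ is simple and not stable.

We now use Mukai's inequality \cite{HMS,BB}: for a triangle $G'\to G\to G''$ with $\Hom(G',G'')=0$,
\[
\ext^1(G,G)\geq\ext^1(G',G')+\ext^1(G'',G'').
\]
Apply it repeatedly, taking for $G'$ a maximal subobject of the top Harder--Narasimhan factor whose stable factors are all isomorphic. Such a block has $\ext^1\geq2$ unless its stable factor is spherical. Since $\ext^1(G,G)=2$, one of the $F^\pm$ is spherical.

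Masses and phases are bounded on $U$. Indeed, as $\cD$ is smooth, every $G$ is a summand of an iterated extension of objects $\RHom(G_j,G)\otimes G'_j$, for a fixed finite list of pairs $(G_j,G_j')$. A stable spherical object is determined by its class and phase, so only finitely many occur as $F^\pm$. No object of $S$ receives a non-zero map from such an $F^+$, or has one to such an $F^-$. Hence $U\setminus S$ is a finite union of closed subsets.

Distinct objects of $S$ are completely orthogonal, so $S$ is separated. Let $\bar U$ be a smooth projective compactification of an affine open subset of $S$. By $(*)$, the closure of the graph in $\bar U\times S$ surjects onto $\bar U$. Since $S$ is a countable union of open subspaces of finite type, the map $\bar U\dashrightarrow S$ is defined in codimension one. So the $2$-form extends to $\bar U$, and $\bar U$ has a unique minimal model $\bar S$. The birational map $S\dashrightarrow\bar S$ is a morphism. It is \'etale because the form on $S$ has no zeros, so it is an open immersion. By $(*)$, we get $S=\bar S$.

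\textbf{Step 4: the equivalence.} The twisted universal family defines a functor $\Db(S,\beta)\to\cD$. Its relative Ext complex is supported on the diagonal, where \eqref{eq:monad} is the Koszul complex. So the functor is fully faithful. It is an equivalence, since a Calabi--Yau category with $\HH^0=\C$ has no non-trivial semiorthogonal decomposition. As $\HH_1(\cD)=0$, the surface $S$ is K3. The skyscraper sheaves are $\sigma$-stable of the same phase, and $Z$ is given by a positive plane. Hence $\sigma$ and $\sigma_h$ lie in $\Stab^\dagger(S,\beta)$.
\end{proof}

Let $T$ be as in Proposition \ref{prop:def}. For $\kappa\in\NS(M)$, let $T_\kappa$ be the component of the relative Picard scheme of $M_T\to T$ through $\kappa$. It is smooth and irreducible, and $T_0=T$.

\begin{prop}\label{prop:dense}
The points $t\in T_\kappa$ for which $M_t$ has a Lagrangian fibration are Zariski dense.
\end{prop}

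\begin{proof}
In this proof we rescale $q$ and $h$ to be integral. Let $e$ be a non-zero multiple of the projection of $\kappa$ to $h^\perp$, chosen to be integral. Then $e=0$ or $q(e)<0$. Fix a small open subset $U\subset T_\kappa$. Rational isotropic lines are dense among the real isotropic lines of $e^\perp$. So infinitely many primitive isotropic classes $f\in e^\perp$ are of type $(1,1)$ at some point of $U$. Only finitely many of them have $|q(h,f)|$ below a given bound. Choose $f$ with $q(h,f)\gg0$, and choose $t\in U$ with $\NS(M_t)_\Q=\langle h,e,f\rangle$.

There is an integer $d$, independent of $f$, such that $d\cdot\NS(M_t)\subset\Z h+\Z e+\Z f$. Indeed, the projection to $\Q e$ has denominator dividing $q(e)$. Moreover, if $f',f$ is a basis of the saturation of $\langle h,f\rangle$ and $h=kf'+k'f$, then $k$ divides $q(h)$.

Suppose that $f$ is not nef. Theorem \ref{thm:hk}(2) gives an integral class $x=ah+bf+b'e$ with $q(x)\geq-N$ and $q(x,h)>0>q(x,f)$. Then $a<0<b$, and
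\[
q(x)\leq q(ah+bf)=a\bigl(q(x,h)+b\,q(h,f)\bigr)\leq-q(h,f)/d^2 .
\]
This is absurd for $q(h,f)\gg0$. So $f$ is nef, and Theorem \ref{thm:hk}(3) applies.
\end{proof}

\begin{cor}\label{cor:K3}
For $t$ in a Zariski dense subset of $T_\kappa$, we have $\cD_t\cong\Db(S,\beta)$ and $\sigma_h\in\Stab^\dagger(S,\beta)$. At such a point the class $v$ of the $E_p$ is primitive, and $M_t=M_\sigma(v)$ for general $\sigma$ near $\sigma_h$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:lagr} and Proposition \ref{prop:dense}. The variety $M_t$ is open and closed in $M_\sigma(v)$, which is irreducible by Theorem \ref{thm:twisted}. So there are no strictly semistable objects of class $v$. By the existence statement in the same theorem, $v$ is primitive.
\end{proof}

We call these points of $T_\kappa$ the \emph{K3 points}.

\section{Non-emptiness of the moduli spaces}\label{sec:nonempty}

From now on $\cD\subset\Db(X)$ is a noncommutative K3 surface. We fix a connected component $\Sigma$ of its stability manifold which admits moduli spaces. We first find one complete family. We then transport semistable objects from the K3 points to $\cD$, and finally move them across the walls in $\Sigma$.

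\subsection{A first moduli space}

\begin{lem}\label{lem:first}
There are $\tau\in\Sigma$ and a complete family of $\tau$-stable objects of the same phase.
\end{lem}

\begin{proof}
We first show that a given $\tau\in\Sigma$ has a stable object which is not spherical, by the method of Bloch and Srinivas \cite{BlS}. Suppose not. Over any algebraically closed field $K\supset\C$, the stable objects for the base change of $\tau$ \cite[Theorem 14.17]{BLM} are then defined over $\C$, because their moduli spaces are finite. Hence $K_0(\cD)_\Q\to K_0(\cD_K)_\Q$ is surjective for such $K$, and by transfer for every field $K\supset\C$.

Let $\pi\in K_0(X\times X)_\Q$ be the class of the kernel of a projection onto $\cD$. Over the generic point of the first factor, $\pi$ agrees with a constant class from $\cD$. Subtracting an exterior product leaves a class which is supported over a proper closed subset and is fixed by the projection in the second factor. By noetherian induction, $\pi$ is a sum of exterior products. The image of its action on cohomology is then spanned by algebraic classes. This contradicts $\HH_2(\cD)\neq0$.

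So there is a stable object whose class $v$ satisfies $v^2\geq0$. Perturb $\tau$ to a general rational stability condition, and replace $v$ by its smallest positive multiple represented by a semistable object. All semistable objects of class $v$ are then stable. So $M_\tau(v)$ is smooth, and it is projective by Lemma \ref{lem:proj}. If $v^2>0$, any of its components is a complete family.

If $v^2=0$, Step 4 in the proof of Theorem \ref{thm:lagr} gives $\cD\cong\Db(S,\beta)$, with all skyscraper sheaves stable of one phase. Normalize this phase to be $1$. Then $\Im Z=\omega\cdot c_1-b\operatorname{rk}$, with $\omega$ and $b$ rational. The class $\omega$ is nef, and it is ample because this remains true near $\tau$. By \cite[Lemma 10.1]{Bri} and its twisted version \cite{HMS}, the heart is a tilt of the category of sheaves, and the other stable objects of phase $1$ are shifts of vector bundles. It follows that $\cF[1]$ is $\tau$-stable for every $\omega$-slope stable twisted bundle $\cF$ with $\Im Z(\cF)=0$. Such bundles exist with arbitrarily large discriminant. So there is a stable object of positive square, and we are in the previous case.
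\end{proof}

Fix $\tau$ and $M$ as in the lemma, and let $v$ be the class of the $E_p$. Let $\Lambda\subset\Z\oplus H^2(M,\Q)$ be the group of pairs $(k,c_1(L))$, where $L$ is a topological line bundle on the $\mu_r$-gerbe of weight $k$ modulo $r$. We give it the form \eqref{eq:euler}. These lattices form a local system over $T$.

\begin{lem}\label{lem:lattice}
The map $c=(\rho,\xi)$ is a Hodge isometry from $\tH(\cD,\Z)$ onto $\Lambda$. The same is true at every K3 point.
\end{lem}

\begin{proof}
The functor $\Phi$ acts on topological K-theory, inducing $\theta$. Taking determinants shows that $c$ maps the Mukai lattice to $\Lambda$. By Riemann--Roch, $\ch(\cR)$ is the image of the inverse of the Euler form. So Corollary \ref{cor:euler} says that $c$ is an isometric embedding.

At a K3 point, $\rho=-(v,-)$ maps onto $\Z$ because $v$ is primitive, and $v^\perp$ maps onto $H^2(M_t,\Z)$ by Theorem \ref{thm:twisted}(1). So $c$ is bijective there, and $\Lambda$ is unimodular. An isometric embedding between unimodular lattices of the same rank is bijective, which gives the claim for $\cD$.
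\end{proof}

\subsection{Existence of semistable objects}

\begin{prop}\label{prop:exist}
Let $h$ be a rational ample class on $M$. Every primitive Hodge class $u\in\tH(\cD,\Z)$ with $u^2\geq-2$ is the class of a $\sigma_h$-semistable object.
\end{prop}

\begin{proof}
Put $\kappa=r\xi(u)$. Choose a smooth connected curve $C\to T_\kappa$ through the point $0$ and a K3 point $1$. By Lemma \ref{lem:lattice} and Theorem \ref{thm:twisted}, there is an object $F\in\cD_1$ of class $u$ which is stable in a chamber adjacent to $\sigma_h$. It is simple and $\sigma_h$-semistable. By Lemma \ref{lem:semireg}, it extends over the completed local ring of $C$ at $1$. By Corollary \ref{cor:const}, the geometric generic member has a $\sigma_h$-semistable reduction at $0$. This reduction has class $u$, since $\kappa$ is defined over $C$.
\end{proof}

\begin{lem}\label{lem:component}
The stability condition $\sigma_h$ lies in $\Sigma$ for all rational $h$ in a non-empty open subset of the ample cone.
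\end{lem}

\begin{proof}
Normalize $\tau$ so that the $E_p$ have phase $1$. Then $\Im Z=q(h,\xi)$ for some $h\in\NS(M)_\R$. The positivity lemma of \cite{BM} says that $\Im Z(G_\Gamma)\geq0$ for all curves $\Gamma$. So $h$ is nef, by \eqref{eq:curve}. As $\tau$ varies, $h$ fills an open set, which therefore consists of ample classes. Take $h$ rational, and regard it as a class in $v^\perp$. After a shear, $Z=-(x,-)+i(h,-)$ with $x\in h^\perp$. The central charge of $\sigma_h$ has the same form, with $v$ in place of $x$.

By Lemma \ref{lem:unique}, $\tau$ and $\sigma_h$ have the same heart, and so the same $\cP(1)$. Let $u\in h^\perp$ be a primitive Hodge class with $u^2\geq-2$. By Proposition \ref{prop:exist}, one of $\pm u$ is the class of an object of $\cP(1)$. So $(x,u)$ and $(v,u)$ are non-zero and have the same sign. Moreover $|(x,u)|/\|u\|$ is bounded below, by the support property for $\tau$. Hence $x$ lies in the same positive cone of $h^\perp$ as $v$, and no class of square $-2$ in $h^\perp$ is orthogonal to a point of the segment $[x,v]$.

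By the covering property in Section \ref{sub:stab}, this segment lifts to a path in $\Sigma$ starting at $\tau$. The heart is constant along the path, because $\Im Z$ is constant. So the path ends at $\sigma_h$.
\end{proof}

The Calabi--Yau structure of $\cD$ lifts to negative cyclic homology, since $\HH_{>2}(\cD)=0$. So Davison's theorems on formality and local structure \cite[Theorems 1.2 and 5.11]{Dav} apply to $\cD$.

\begin{lem}\label{lem:wall}
If a class $u$ is represented by a semistable object in one chamber of $\Sigma$, then the same holds at every point of $\Sigma$.
\end{lem}

\begin{proof}
Semistability is a closed condition, so it suffices to cross one wall at a general point $\tau_0$. Take a path $\tau_s$ through it with $Z_s=Z_0+sZ'$ and $Z_s(u)=-1$. Let $F$ be an object of class $u$ which is semistable for small $s>0$. Let $\mathcal C$ be the extension closure of its $\tau_0$-stable factors. For small $s$, an object of class $u$ in $\mathcal C$ is $\tau_s$-semistable if and only if $s\,\Im Z'\geq0$ on all its subobjects in $\mathcal C$.

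By formality, $\mathcal C$ is the category of finite-dimensional nilpotent modules over the preprojective algebra of the Ext quiver. This algebra is isomorphic to its opposite, by an isomorphism fixing the vertices. So $\mathcal C$ has an exact duality which fixes each stable factor. The dual of $F$ has class $u$ and is semistable for small $s<0$.
\end{proof}

\begin{thm}\label{thm:nonempty}
Let $u\in\tH(\cD,\Z)$ be a primitive Hodge class with $u^2\geq-2$. Then $M_\tau(mu)\neq\emptyset$ for every $\tau\in\Sigma$ and every $m\geq1$. Every integral Hodge class is the class of an object of $\cD$.
\end{thm}

\begin{proof}
We may take $m=1$. Suppose first that $(u,v)\neq0$. A class $u'$ has $\sigma_h$-central charge on the same line as that of $u$ only if $h$ is orthogonal to $\rho(u)\xi(u')-\rho(u')\xi(u)$. This class is non-zero unless $u'$ is proportional to $u$. So for general $h$ as in Lemma \ref{lem:component}, the point $\sigma_h\in\Sigma$ lies on no wall for $u$. Proposition \ref{prop:exist} and Lemma \ref{lem:wall} give the result.

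If $(u,v)=0$, choose a primitive Hodge class $v'$ of positive square with $(v',v)\neq0$ and $(v',u)\neq0$. By the first case and Lemma \ref{lem:proj}, there is a complete family of stable objects of class $v'$. We repeat the argument with this family.

Finally, the lattice of Hodge classes is generated by its primitive classes of positive square. This gives the last assertion.
\end{proof}

Conversely, let $\tau$ be generic for $mv_0$, and suppose that $M_\tau(mv_0)\neq\emptyset$. A stable factor then has class $kv_0$ with $k^2v_0^2\geq-2$, so $v_0^2\geq-2$. This proves Theorem \ref{thm:B}(1). Corollary \ref{cor:C} follows from Lemma \ref{lem:first}, Corollary \ref{cor:K3}, Lemma \ref{lem:lattice} and Theorem \ref{thm:nonempty}.

\section{Symplectic resolution and deformation type}\label{sec:type}

Let $v_0$ be a primitive Hodge class with $v_0^2>0$, and let $\tau\in\Sigma$ be generic for $mv_0$. Write $M_k=M_\tau(kv_0)$. These spaces are non-empty by Theorem \ref{thm:nonempty}. Adding objects of class $v_0$ shows that $\tau$ is generic for $kv_0$ for all $k\leq m$. We first prove that $M_m$ is a projective symplectic variety, and then identify its deformation type.

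\subsection{Local structure and projectivity}

\begin{prop}\label{prop:local}
The space $M_m$ is a normal irreducible $\Q$-factorial projective symplectic variety of dimension $m^2v_0^2+2$. Stable objects are dense in the corresponding stack. If $(m,v_0^2)=(2,2)$, the blow-up $\widetilde M_2$ of the reduced singular locus is a symplectic resolution. In the other cases with $m\geq2$, the variety $M_m$ is singular and terminal, and has no symplectic resolution.
\end{prop}

\begin{proof}
By \cite[Theorem 5.11]{Dav}, the stack and its good moduli space are modelled \'etale locally on the zero fibre of the moment map of the Ext quiver. These are the models which occur on a K3 surface for the same $m$ and $v_0^2$. So we may use the local results of \cite{KLS,LS}.

The stack is a normal local complete intersection with dense stable locus, and $M_m$ has symplectic singularities. For $m\geq2$ and $(m,v_0^2)\neq(2,2)$, the stack is regular in codimension three, and the singular locus of $M_m$ is non-empty of codimension at least four. So $M_m$ is terminal. For $(m,v_0^2)=(2,2)$, the blow-up is a crepant resolution, and hence is symplectic. Its non-trivial fibres are lines and smooth quadric threefolds.

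For irreducibility we follow \cite[Section 4]{KLS}. Suppose that a connected component $M$ of $M_m$ consists of stable objects. By Lemma \ref{lem:proj}, it is a complete family. If $G$ is a semistable object of the same class and phase outside $M$, then $\Phi(G)[1]$ is a vector bundle of rank $\dim M-2$. It has the same Chern classes as $\Phi(E_p)[1]$, whose top Chern class is $1$ by Lemma \ref{lem:diag}. This is absurd. Thus $M_1$ is connected, and for $m\geq2$ every component contains a strictly semistable point. The strictly semistable locus is covered by the images of the $M_k\times M_{m-k}$. These all contain the image of $M_1^m$, so the locus is connected by induction. Hence $M_m$ is connected, and it is irreducible because it is normal.

We turn to $\Q$-factoriality; compare \cite{KLS,Sac}. If $(m,v_0^2)\neq(2,2)$, the stack is locally factorial, by Grothendieck's theorem on complete intersections. A Weil divisor on $M_m$ thus gives a line bundle on the stack, on which the scalars act trivially. At a direct sum of $m$ objects of class $v_0$, the $m$ weights of this line bundle do not depend on the summands, as $M_1$ is connected. By symmetry they are equal, so they vanish. Since the stacks of all classes $kv_0$ are connected, the stabilizer of every polystable object acts trivially. So the line bundle descends to $M_m$.

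In the case $(2,2)$, all curves contracted by $\widetilde M_2\to M_2$ are numerically proportional, and the exceptional divisor is negative on them. Adding a rational multiple of it to the strict transform of a Weil divisor gives a relatively numerically trivial divisor. This descends by the relative base point free theorem, so $M_2$ is $\Q$-factorial.

Projectivity now follows from Lemma \ref{lem:proj}. A singular $\Q$-factorial terminal variety has no crepant resolution, which gives the last assertion.
\end{proof}

\subsection{The deformation type}
A projective symplectic variety is \emph{primitive} if $h^1(\cO)=0$ and $h^2(\cO)=1$. We use two facts about such a variety $Y$.

First, the locally trivial deformation class of a $\Q$-factorial terminalization $Y'\to Y$ depends only on the birational class of $Y$ \cite[Theorem 6.16]{BL}. We call it the \emph{type} of $Y$.

Second, the type is locally constant in flat projective families of primitive symplectic varieties. Indeed, by \cite{Nam}, all deformations of $Y'$ are locally trivial, and contraction gives a finite surjection $\operatorname{Def}(Y')\to\operatorname{Def}(Y)$. A small deformation of $Y'$ lying over a projective deformation of $Y$ is again projective, terminal and $\Q$-factorial; see \cite[Section 5]{BL}.

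\begin{thm}\label{thm:type}
If $(m,v_0^2)=(2,2)$, then $\widetilde M_2$ is a projective hyperk\"ahler manifold of OG10 type. Otherwise $M_m$ is a locally trivial deformation of a moduli space of sheaves on a K3 surface with the same $m$ and $v_0^2$.
\end{thm}

\begin{proof}
We deform only the stable locus of $M_m$, and then recover a projective family by the minimal model program, as in \cite{KLSV}.

\textbf{Step 1: a family of birational models.} Apply Proposition \ref{prop:def} to the complete family $M=M_1$. After an \'etale base change near $0$, choose disjoint sections $p_1,\dots,p_m$ of $M_T\to T$ along which the gerbe is trivial. Put $G_1=E_{p_1}$. Inductively, $\RHom(E_{p_k},G_{k-1})$ is a non-zero vector bundle on $T$, placed in degree $1$. After shrinking $T$, a nowhere vanishing section of it defines an extension $G_k$ of $E_{p_k}$ by $G_{k-1}$. There are no morphisms between these two objects in either direction. So $G_k$ is simple on every fibre.

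By Lemma \ref{lem:semireg}, the space of simple objects of class $mv_0$ is smooth over $T$. Let $\cN$ be the open subspace formed by those components of its fibres which meet the section $G_m$. By Proposition \ref{prop:local}, the fibre $\cN_0$ contains the stable locus of $M_m$ as a dense open subset. At a K3 point $t$, the object $G_{m,t}$ is semistable for general $\sigma$ near $\sigma_h$. So $\cN_t$ is birational to the moduli space $M_\sigma(mv_0)$ on a twisted K3 surface.

Over a dense open subset $T^\circ\subset T$ there is a smooth projective family which is fibrewise birational to $\cN$. The K3 points are Zariski dense. After shrinking $T^\circ$, every fibre therefore has $h^{1,0}=0$ and $h^{2,0}=1$, and carries a generically non-degenerate $2$-form. Choose a smooth connected curve $C\to T$ through $0$ and through a K3 point $1\in T^\circ$, such that $C\setminus\{0\}$ maps to $T^\circ$.

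The fibre $\cN_0$ defines a divisorial valuation of the function field of $\cN_C$, with residue field $\C(M_m)$. To check this, replace $\cN_C$ by an open subspace of finite type whose fibre over $0$ is the stable locus. Distinct stable objects of the same phase have no morphisms between them. So the boundary of the diagonal in $\cN_C\times_C\cN_C$ has no point over $0$. It also has smaller dimension than $\cN_C$. Removing the closure of its projection leaves a separated space which contains the generic point of $\cN_0$.

\textbf{Step 2: a flat projective family.} The smooth projective model of $\cN_1$ has a good minimal model of Kodaira dimension zero. By \cite[Theorem 1.2]{HMX}, a smooth projective family has a relative good minimal model as soon as one fibre has a good minimal model. After a finite base change, choose a semistable projective model of $\cN_C$ over $C$. By \cite[Theorem 1.1]{HX}, the existence of a good minimal model extends from an open subset of $C$ to all of $C$. Running the minimal model program, we obtain a projective family $\cY\to C$ with $K_\cY\sim_{\Q,C}0$, such that every pair $(\cY,\cY_c)$ is dlt.

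No $\cN_c$ is uniruled. Exceptional divisors over a smooth variety are uniruled, and so are the divisors contracted by the minimal model program. Hence $\cN_c$ is birational to a component $Y$ of $\cY_c$. This component is normal, and adjunction gives $K_Y+D_Y\sim_\Q0$, where $D_Y$ is effective and contains the intersections with the other components. Since $Y$ is not uniruled, the canonical class of a resolution is pseudo-effective. It follows that $D_Y=0$ and that $Y$ has canonical singularities. As $\cY_c$ is connected, $Y=\cY_c$.

So $\cY\to C$ is a flat projective family of varieties with canonical singularities and numerically trivial canonical class. Each fibre has a generically non-degenerate $2$-form on a resolution, and is therefore symplectic. The numbers $h^i(\cO_{\cY_c})$ are constant, since the singularities are rational. Hence all fibres are primitive.

\textbf{Step 3: conclusion.} The type of $\cY_c$ does not depend on $c$. The fibre $\cY_0$ is birational to $M_m$, and $\cY_1$ is birational to a moduli space on a twisted K3 surface with the same $m$ and $v_0^2$. By Proposition \ref{prop:local}, a $\Q$-factorial terminalization of $M_m$ is $\widetilde M_2$ in the case $(2,2)$, and is $M_m$ itself otherwise. The result now follows from Theorem \ref{thm:twisted}.
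\end{proof}

Theorem \ref{thm:nonempty}, Proposition \ref{prop:local} and Theorem \ref{thm:type} together prove Theorems \ref{thm:A} and \ref{thm:B}.

\begin{rmk}\label{rmk:dhmv}
The SYZ theorem enters only in Proposition \ref{prop:dense}. Suppose that $v_0^2=2$ and that $M_\tau(v_0)$ is known to be non-empty. Then the proof of Theorem \ref{thm:A} uses it only for deformations of the fourfold $M=M_\tau(v_0)$, where it follows from \cite{DHMV}.

Indeed, compare the components in $H^{4,0}\otimes H^{0,4}$ of the identity $c_4(\cR[1])=[\Delta]$. This gives $\int\eta^2\bar\eta^2=2q(\eta,\bar\eta)^2$. By the Fujiki relation, $\int l^2l'^2=2q(l,l')^2$ whenever $q(l)=0$. The lattice $v_0^\perp$ has signature $(3,20)$ and discriminant $2$, and it embeds isometrically in $H^2(M,\Z)$. It contains a saturated isotropic sublattice of rank two, and so contains classes $l,l'$ with $q(l)=0$ and $q(l,l')=1$. By \cite[Theorem 1.5]{DHMV}, $M$ is of K3$^{[2]}$ type, and the SYZ statement is known for this type \cite[Theorem 1.3]{DHMV}.
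\end{rmk}

\begin{thebibliography}{DHMV24}

\bibitem[ALT26]{ALT} A.~Aravena, P.~Liu, J.~Tevelev, \emph{Gepner stability conditions on hypersurface categories}, arXiv:2611.05350.
\bibitem[AV15]{AV1} E.~Amerik, M.~Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, IMRN (2015).
\bibitem[AV20]{AV2} E.~Amerik, M.~Verbitsky, \emph{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}, IMRN (2020).
\bibitem[BB17]{BB} A.~Bayer, T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017).
\bibitem[Bet26]{Betti} \emph{The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.
\bibitem[BL22]{BL} B.~Bakker, C.~Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. 790 (2022).
\bibitem[BLM+21]{BLM} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry, P.~Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
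\bibitem[BlS83]{BlS} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[BM14]{BM} A.~Bayer, E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Bri08]{Bri} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem[BS94]{BS} S.~Bando, Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994.
\bibitem[CW10]{CW} A.~C\u ald\u araru, S.~Willerton, \emph{The Mukai pairing, I: a categorical approach}, New York J. Math. 16 (2010).
\bibitem[Dav21]{Dav} B.~Davison, \emph{Purity and 2-Calabi--Yau categories}, arXiv:2106.07692.
\bibitem[DHMV24]{DHMV} O.~Debarre, D.~Huybrechts, E.~Macr\`i, C.~Voisin, \emph{Computing Riemann--Roch polynomials and classifying hyper-K\"ahler fourfolds}, J. Amer. Math. Soc. 37 (2024).
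\bibitem[EM26]{EM} P.~Engel, M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem[Har74]{Har} R.~Harvey, \emph{Removable singularities for positive currents}, Amer. J. Math. 96 (1974).
\bibitem[HL10]{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem[HMS08]{HMS} D.~Huybrechts, E.~Macr\`i, P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008).
\bibitem[HMX18]{HMX} C.~Hacon, J.~McKernan, C.~Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. 20 (2018).
\bibitem[HNW11]{HNW} D.~Huybrechts, M.~Nieper-Wi\ss kirchen, \emph{Remarks on derived equivalences of Ricci-flat manifolds}, Math. Z. 267 (2011).
\bibitem[HT10]{HT} D.~Huybrechts, R.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).
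\bibitem[HX13]{HX} C.~Hacon, C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. 192 (2013).
\bibitem[Ike21]{Ike} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).
\bibitem[KLS06]{KLS} D.~Kaledin, M.~Lehn, C.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. 164 (2006).
\bibitem[KLSV18]{KLSV} J.~Koll\'ar, R.~Laza, G.~Sacc\`a, C.~Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).
\bibitem[Kuz19]{Kuz} A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. 753 (2019).
\bibitem[Lan75]{Lan} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[LC07]{LC} J.~Le, X.-W.~Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).
\bibitem[LL97]{LL} E.~Looijenga, V.~Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
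\bibitem[LPZ20]{LPZ} C.~Li, L.~Pertusi, X.~Zhao, \emph{Elliptic quintics on cubic fourfolds, O'Grady 10, and Lagrangian fibrations}, arXiv preprint, 2020.
\bibitem[LS06]{LS} M.~Lehn, C.~Sorger, \emph{La singularit\'e de O'Grady}, J. Algebraic Geom. 15 (2006).
\bibitem[Mar02]{Mar1} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
\bibitem[Mar11]{Mar2} E.~Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, arXiv:1105.3223.
\bibitem[Mar16]{Mar3} E.~Markman, \emph{Naturality of the hyperholomorphic sheaf over the cartesian square of a manifold of $K3^{[n]}$-type}, arXiv:1608.05798.
\bibitem[MM15]{MM} E.~Markman, S.~Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.
\bibitem[MS18]{MS} E.~Macr\`i, P.~Stellari, \emph{Lectures on non-commutative K3 surfaces, Bridgeland stability, and moduli spaces}, arXiv:1807.06169.
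\bibitem[MZ16]{MZ} C.~Meachan, Z.~Zhang, \emph{Birational geometry of singular moduli spaces of O'Grady type}, Adv. Math. 296 (2016).
\bibitem[Nam06]{Nam} Y.~Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. Reine Angew. Math. 599 (2006).
\bibitem[NTT26]{NTT} H.~Nuer, T.~Tajakka, S.~Tirabassi, \emph{Projectivity of Bridgeland moduli spaces on twisted varieties}, arXiv:2612.35369.
\bibitem[OAI26]{OAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, github.com/openai/math, 2026.
\bibitem[OG99]{OG} K.~O'Grady, \emph{Desingularized moduli spaces of sheaves on a K3}, J. Reine Angew. Math. 512 (1999).
\bibitem[Per22]{Per} A.~Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compos. Math. 158 (2022).
\bibitem[PPZ22]{PPZ} A.~Perry, L.~Pertusi, X.~Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).
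\bibitem[Sac23]{Sac} G.~Sacc\`a, \emph{Moduli spaces on Kuznetsov components are irreducible symplectic varieties}, arXiv:2304.02609.
\bibitem[Shk13]{Shk} D.~Shklyarov, \emph{Hirzebruch--Riemann--Roch-type formula for DG algebras}, Proc. Lond. Math. Soc. 106 (2013).
\bibitem[Sim92]{Sim} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[To\"e08]{Toe} B.~To\"en, \emph{Anneaux de d\'efinition des dg-alg\`ebres propres et lisses}, Bull. Lond. Math. Soc. 40 (2008).
\bibitem[TV07]{TV} B.~To\"en, M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[Ver96]{Ver1} M.~Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).
\bibitem[Ver97]{Ver2} M.~Verbitsky, \emph{Hyperholomorphic sheaves and new examples of hyperk\"ahler manifolds}, arXiv:alg-geom/9712012.
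\bibitem[VP21]{VP} D.~Villalobos-Paz, \emph{Moishezon spaces and projectivity criteria}, arXiv:2105.14630.
\bibitem[Yos06]{Yos} K.~Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. 45 (2006).

\end{thebibliography}
\end{document}
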